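\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{q}{Question}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Diff}{Diff}

\title{Rapid mixing, diffusion and positive entropy for almost every $C^1$ perturbation of the standard map}
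\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a random area preserving diffeomorphism $h$, as $C^1$-close to the identity as one wishes, with the following property. For every value of the parameter $k$, almost surely, the perturbation $h\circ f_k$ of the standard map has superpolynomial decay of correlations, has positive metric entropy, and its momentum satisfies a non-degenerate central limit theorem. The map $h$ is drawn once, so the dynamics is deterministic. The method uses no hyperbolicity of the unperturbed map. It shows that on every closed connected manifold of dimension at least two, rapidly mixing diffeomorphisms with positive metric entropy are $C^1$-dense among volume preserving diffeomorphisms, and among symplectomorphisms.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

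A central problem in conservative dynamics is to decide when a deterministic system has the statistics of a random one. The usual test case is the standard map
\[
f_k(x,y)=(2x-y+k\sin(2\pi x),\,x),\qquad (x,y)\in\T^2=\R^2/\Z^2,
\]
which preserves the Lebesgue measure $m$. At each iterate the \textbf{momentum} $p=x-y$ receives the kick $k\sin(2\pi x)$. The picture proposed by Chirikov \cite{chirikov} for the chaotic regime has three parts: the metric entropy is positive, correlations decay quickly, and the momentum, lifted to $\R$, diffuses like a random walk. The first part is the subject of Sinai's conjecture \cite[p.~144]{sinai}.

For large $k$, Obata \cite{obata} proved that the measure of maximal entropy of $f_k$ is unique and Bernoulli. He also raised the problem of controlling the ergodic components of the Lebesgue measure. Berger and Turaev \cite{bt} obtained positive metric entropy after a $C^\infty$-small perturbation. Very recently, positive metric entropy of $f_k$ itself was proved for all large $k$ by OpenAI \cite{openai}, and with explicit bounds by Slijep\v{c}evi\'c \cite{slij}.

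These results on entropy produce chaos on a part of the torus, and give no rate of mixing for $m$. Indeed, for a generic large $k$ the map $f_k$ has elliptic islands \cite{duarte}, and for small $k$ invariant circles keep the momentum bounded. Decay of correlations is known when fresh noise is added at every iterate \cite{bxy}, but the system is then a Markov chain.

In this paper we obtain all three parts of Chirikov's picture, on the whole torus and for every $k$, for deterministic maps arbitrarily $C^1$-close to $f_k$.

\subsection*{Random perturbations and main results}

Let $\Diff^1_m(M)$ be the group of $C^1$-diffeomorphisms of $M$ that preserve $m$. A map close to $f_k$ has a lift to the cylinder $\{(x,p)\}=\R/\Z\times\R$ which is close to that of $f_k$. We write $p_n$ for the momentum after $n$ iterates of this lift.

\begin{maintheorem}\label{thm.standard}
Every neighborhood of the identity in $\Diff^1_m(\T^2)$ carries a probability measure $\PP$ such that, for every $k\in\R$ and $\PP$-almost every $h$, the map $g=h\circ f_k$ has the following properties.
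\begin{enumerate}
\item \textbf{Rapid mixing:} correlations of H\"older functions with respect to $m$ decay faster than any power of $n$.
\item \textbf{Positive metric entropy:} $h_m(g)>0$.
\item \textbf{Diffusion:} for an initial point with law $m$, the variable $(p_n-p_0)/\sqrt n$ converges in law to a centered Gaussian with positive variance.
\end{enumerate}
\end{maintheorem}

The first two items are cases of general theorems. From now on $M$ is a closed connected manifold of dimension $d\ge2$, and $m$ is a smooth volume of total mass one.

\begin{maintheorem}\label{thm.mixing}
For every neighborhood $\mathcal U$ of the identity in $\Diff^1_m(M)$ there are a probability measure $\PP$ on $\mathcal U$ and $\kappa>0$ with the following property. Let $f:M\to M$ be any bimeasurable bijection that preserves $m$. Then for $\PP$-almost every $h$, the map $g=h\circ f$ satisfies:
\begin{enumerate}
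\item there is $C(g)$ such that for all $\alpha\in(0,1]$, all $\alpha$-H\"older functions $\varphi,\psi$ and all $n\geq 1$,
\[
\Big|\int\varphi\cdot\psi\circ g^n\,dm-\int\varphi\,dm\int\psi\,dm\Big|\le C(g)\,\|\varphi\|_\alpha\|\psi\|_\alpha\,e^{-\kappa\alpha(\log n)^{5/2}};
\]
\item $g$ is mixing of all orders;
\item for every H\"older function $\varphi$ of zero average, $n^{-1/2}\sum_{t<n}\varphi\circ g^t$ converges in law to the centered Gaussian of variance $D(\varphi)=\sum_{t\in\Z}\int\varphi\cdot\varphi\circ g^t\,dm\geq 0$.
\end{enumerate}
If $m$ is the volume of a symplectic form, $\PP$ can be chosen so that $h$ is symplectic.
\end{maintheorem}

\begin{maintheorem}\label{thm.entropy}
In Theorem \ref{thm.mixing}, suppose that $f$ is a $C^2$-diffeomorphism. Then $h_m(h\circ f)>0$ for $\PP$-almost every $h$.
\end{maintheorem}

Smooth maps are $C^1$-dense among volume preserving diffeomorphisms \cite{avila} and among symplectomorphisms \cite{zehnder}. This gives the following.

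\begin{corollary}\label{cor.density}
The diffeomorphisms that have positive metric entropy and satisfy the three conclusions of Theorem \ref{thm.mixing} are dense in $\Diff^1_m(M)$. The same holds among $C^1$-symplectomorphisms.
\end{corollary}

Let us compare this with earlier work on general manifolds. Bernoulli diffeomorphisms exist in every dimension $d\geq 2$ \cite{katok,dp}, and every surface carries examples with polynomial decay of correlations \cite{pss}. These are special constructions. Near an arbitrary conservative map, Bonatti and Crovisier \cite{bc} obtained $C^1$-generic transitivity. Avila, Crovisier and Wilkinson \cite{acw} obtained $C^1$-generic ergodicity and weak mixing under the assumption of positive entropy. The conclusions of Corollary \ref{cor.density} are of a different kind, and in general they are not generic: by Bochi's theorem \cite{bochi}, a generic area preserving diffeomorphism of a surface is Anosov or has zero metric entropy.

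\subsection*{Comments and strategy of the proof of Theorem \ref{thm.mixing}}

The map $h$ is a composition of independent local perturbations at all the scales $\sigma_j=2^{-j}$. We approximate $g$ by a Markov chain $P_j$ in which the perturbations of scale at least $\sigma_j$ are frozen, while the finer ones are drawn afresh at each step. The noise in $P_j$ is smaller than $\sigma_j$, so diffusion alone would need a time at least $\sigma_j^{-2}$ to mix. The main step, Theorem \ref{thm.gap}, is that almost surely $P_j$ mixes in time $\exp(Cj^{2/5})$. In so short a time an orbit rarely comes back within distance $\sigma_j$ of itself. It therefore cannot tell fresh noise from frozen noise, and the statistics of $P_j$ pass to $g$.

The proof of Theorem \ref{thm.gap} has two parts. First we estimate the probability that two trajectories nearly form a loop, by an induction that cuts the loop at one point. This bounds the Hilbert--Schmidt norm of a power of $P_j$. It follows that the almost invariant sets of $P_j$ can be approximated by a rather small family of candidates. Next we note that a frozen perturbation located on the boundary of a given candidate spoils it with probability at least $1/4$. The family is small enough for a union bound, so an almost invariant set has very little boundary at any scale. Since $d\ge2$, this contradicts the isoperimetric inequality.

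Several ideas come from elsewhere. That a frozen medium acts as fresh noise until the first self-intersection is the argument of Kesten and Papanicolaou \cite{kp}. Multiscale comparisons between frozen media and diffusions appear in \cite{av,egh}, and periodic iteration of random surface maps is studied in \cite{dfo}. Random perturbations along recurrent orbits are the theme of \cite{kh}. Proving a spectral gap from a trace bound and a separate argument against the remaining eigenvalues is in the spirit of \cite{sx}. The use of a unitary representation in Lemma \ref{lem.pair} goes back to Furstenberg \cite{furstenberg}, and the dynamical balls of variable radius in Section \ref{sec.entropy} go back to Ma\~n\'e \cite{mane}.

\subsection*{Questions and remarks}

Theorem \ref{thm.standard} says nothing about the unperturbed map. By KAM theory, items 1 and 3 cannot hold for $C^\infty$-small Hamiltonian perturbations when $k$ is small. The derivative of our $h$ has modulus of continuity $C\exp(-\kappa|\log r|^{1/5})$. This is better than any negative power of $|\log r|$, but it is not H\"older.

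\begin{q}
Does Theorem \ref{thm.standard} hold in class $C^{1+\alpha}$ for small $\alpha$, with polynomial decay of correlations? Does it hold if only the function $k\sin(2\pi x)$ is perturbed?
\end{q}

\begin{q}
Is the map $g$ of Theorem \ref{thm.standard} almost surely Bernoulli?
\end{q}

\subsection*{Organization of the paper}

Section \ref{sec.prel} defines $h$ and the chains $P_j$. Section \ref{sec.loops} contains the estimates on loops, and Section \ref{sec.gap} the mixing of $P_j$. Theorems \ref{thm.mixing}, \ref{thm.entropy} and \ref{thm.standard} are proved in Sections \ref{sec.mixing}, \ref{sec.entropy} and \ref{sec.diffusion}, in this order.

\section{Preliminaries}\label{sec.prel}

\subsection{The random diffeomorphism}

Fix a Riemannian metric with volume $m$, compatible with the symplectic form if there is one. Around each point take a chart that sends $m$ to the Lebesgue measure (a Darboux chart in the symplectic case) and whose derivative at the point is an isometry. We take these charts with uniform size and uniform bounds on their derivatives.

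Let $\mathfrak g=\mathfrak{sl}(d,\R)$, or the symplectic Lie algebra in the symplectic case. Fix divergence free (or Hamiltonian) vector fields $V_\xi$ and $W_\zeta$ on $\R^d$, depending linearly on $\xi\in\R^d$ and $\zeta\in\mathfrak g$, supported in $\{|y|<14\}$, and such that $V_\xi(y)=\xi$ and $W_\zeta(y)=\zeta y$ for $|y|\le12$.

Let $j_0$ be large. For $j\ge j_0$ put
\[
\sigma_j=2^{-j},\qquad \eps_j=\exp(-j^{1/5}),
\]
and fix a maximal $\sigma_j$-separated set $\cC_j\subset M$. Its elements are the \textbf{cells of level $j$}. For $c\in\cC_j$ we write $B_c(t)=B(c,t\sigma_j)$. The balls $B_c(1)$ cover $M$, and for fixed $t$ the balls $B_c(t)$ have bounded overlap.

Each cell has two \textbf{variables}: $\xi_c$, uniform in $[-1,1]^d$, and $\zeta_c$, uniform in $\{\zeta\in\mathfrak g:\|\zeta\|\le 1/100\}$. All the variables are independent. Let $h_c$ be the time $\eps_j$ map of $W_{\zeta_c}$ followed by that of $V_{\xi_c}$, rescaled by $\sigma_j$ and read in the chart centered at $c$. It preserves $m$, it is supported in $B_c(15)$, and
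\begin{equation}\label{eq.affine}
h_c(y)=e^{\eps_j\zeta_c}y+\eps_j\sigma_j\xi_c\qquad\text{for }y\in B_c(11).
\end{equation}
Let $h_j$ be the composition of the maps $h_c$, $c\in\cC_j$, in a fixed order, and let
\[
h=\lim_{j\to\infty}h_j\circ\dots\circ h_{j_0}.
\]
We write $h_{\le j}$, $h_{>j}$, and so on, for the partial compositions.

By bounded overlap, the distances from $h_j$ to the identity in $C^0$, $C^1$ and $C^2$ are $O(\eps_j\sigma_j)$, $O(\eps_j)$ and $O(\eps_j/\sigma_j)$. Hence the limit exists in $C^1$, and $h\in\mathcal U$ if $j_0$ is large. The measure $\PP$ is the law of $h$. Summing over the levels, $Dh$ has modulus of continuity
\begin{equation}\label{eq.modulus}
C\sum_j\eps_j\min(1,r/\sigma_j)\le C\exp(-\kappa|\log r|^{1/5}).
\end{equation}
We also take $j_0$ so large that the following hold. The charts are $1.01$-bi-Lipschitz on the balls $B_c(100)$. Any composition of maps $h_c$ of levels $\ge j$, taken in the prescribed order, is $2$-bi-Lipschitz and moves points by at most $\sigma_j/10$. We use this last fact without further mention.

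\medskip
\noindent\textbf{Constants.} The letters $C$ and $\kappa$ denote large and small positive constants that depend only on $M$ and $j_0$. We write $\Lambda_j$ for any quantity $\exp(Cj^{1/5})$, and $Q_j$ for any quantity $\exp(Cj^{2/5})$. All of these may change from line to line.

\subsection{Partially frozen chains}

Fix $f$ as in Theorem \ref{thm.mixing} and $j_0\le j\le\infty$. Call the variables of levels $\le j$ \textbf{frozen}, and denote them by $\omega$. Let $g_t$, $t\in\Z$, be copies of $h\circ f$ that share $\omega$, and whose other variables are independent. Let $X_0$ have law $m$, independently of all the variables, and define $X_t=g_t(X_{t-1})$ for $t\in\Z$.

Given $\omega$, this is a stationary Markov chain. We denote its operator on $L^2(m)$ by $P_j$, so that the reversed chain has operator $P_j^*$. We write $\mathbf P,\mathbf E$ for probability and expectation given $\omega$, and $\PP,\EE$ when $\omega$ is averaged as well. For $j=\infty$ the chain is an orbit of $g$.

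All the maps preserve $m$. Therefore the position at any given time, or at any given stage inside a step, has law $m$ and is independent of the variables of the cells.

The transition kernel has a density which satisfies
\begin{equation}\label{eq.kernel}
P_j(x,y)\le\Lambda_j\sigma_j^{-d}\,\one\{\dist(y,h_{\le j}f(x))\le\sigma_j/10\}.
\end{equation}
To see this, take $c\in\cC_{j+1}$ with $h_{\le j}f(x)\in B_c(1)$, condition on all the variables but $\xi_c$, and use \eqref{eq.affine}.

We call $X_t$ the \textbf{endpoint} of step $t$. The step \textbf{meets} the cell $c$ if the point lies in $B_c(15)$ when $h_c$ is applied. The endpoint then lies in $B_c(16)$. Whether a step meets $c$ is decided before the variables of $c$ are used, both forwards and backwards in time. If it does not meet $c$, these variables play no role.

\begin{lemma}\label{lem.refresh}
Run finitely many trajectories forward for finitely many steps, from initial points independent of the variables, and arrange the steps into successive groups. Let $\mathcal D$ be the event that endpoints from different groups are at distance at least $32\sigma_i$. The joint law of the trajectories and of the variables of levels $<i$, restricted to $\mathcal D$, does not change if the variables of levels $\ge i$ are drawn afresh for each group.
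\end{lemma}

\begin{proof}
Reveal the variables of a cell only when the cell is met. This couples the two models until a group meets a cell of level $\ge i$ that an earlier group has met. When this happens, $\mathcal D$ fails in both models.
\end{proof}

\subsection{Two effects of a single level}

For a function $v$ and a ball $B$, put $\osc(v;B)=\inf_{t\in\R}\int_B|v-t|\,dm$.

\begin{lemma}\label{lem.translation}
Let $c\in\cC_i$, and fix $\zeta_c$ and two bounded functions $v,w$. With probability at least $1/4$ in $\xi_c$,
\[
\int_{B_c(8)}|v\circ h_c-w|\,dm\ge\kappa\,\eps_i\osc(v;B_c(5)).
\]
\end{lemma}

\begin{proof}
Suppose that the integral is at most $\eta$ on a set $G$ of values of $\xi_c$ of probability greater than $3/4$. If $|\xi|_\infty\le1/(2d)$, then $G$ intersects $G+\xi$. By \eqref{eq.affine},
\[
\int_{B_c(7)}|v(y+\eps_i\sigma_i\xi)-v(y)|\,dy\le2\eta.
\]
Let $B$ be the Euclidean ball of radius $6\sigma_i$ in the chart, so that $B_c(5)\subset B\subset B_c(7)$. Cut a vector $z$ with $|z|\le12\sigma_i$ into $C/\eps_i$ equal parts. By convexity of $B$,
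\[
\int_{B\cap(B-z)}|v(y+z)-v(y)|\,dy\le C\eta/\eps_i.
\]
Averaging over $z$ gives $\osc(v;B)\le C\eta/\eps_i$.
\end{proof}

The second effect is the separation of nearby points. Let $h_{\ge i}$ and $h'_{\ge i}$ share the variables of level $i$. At each finer level, their variables may be shared or independent. Define a contraction $K_i$ of $L^2(M\times M)$ by
\[
K_i\Psi(x,x')=\EE\,\Psi(h_{\ge i}x,h'_{\ge i}x').
\]

\begin{lemma}\label{lem.pair}
If $\Psi$ vanishes outside $\{\dist(x,x')<\sigma_i\}$, then $\|K_i\Psi\|\le e^{-\kappa\eps_i^2}\|\Psi\|$.
\end{lemma}

\begin{proof}
We first show that for $\Phi\in L^2(\R^d)$,
\begin{equation}\label{eq.linear}
\beta^2:=\int\Var_\zeta\Phi(e^{\eps_i\zeta}v)\,dv\ge\kappa\eps_i^2\|\Phi\|^2.
\end{equation}
With probability $0.99$, the function $\Phi\circ e^{\eps_i\zeta}$ is within $10\beta$ of its mean in $L^2$. Left multiplication by a group element $\gamma$ within $\kappa\eps_i$ of the identity moves the law of $e^{\eps_i\zeta}$ by at most $1/2$ in total variation. Hence $\|\Phi\circ\gamma-\Phi\|\le20\beta$ for such $\gamma$. Taking products, $\|\Phi\circ e^\zeta-\Phi\|\le C\beta/\eps_i$ whenever $\|\zeta\|\le1$.

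If \eqref{eq.linear} failed for every $\kappa$, there would thus be a sequence of almost invariant unit vectors $\Phi$. A limit of the projections of $|\Phi|^2dv$ to the projective space would be a probability measure invariant by the whole special linear (or symplectic) group. There is no such measure.

We now use that
\[
\|\Psi\|^2-\|K_i\Psi\|^2=\iint\Var\Psi(h_{\ge i}x,h'_{\ge i}x')\,dm(x)\,dm(x').
\]
For each $c\in\cC_i$, this variance is at least the expected variance in $(\xi_c,\zeta_c)$ given the other variables. We average this bound over the boundedly many $c$ with $x\in B_c(4)$.

Write $h_{\ge i}=b\circ h_c\circ a$ and $h'_{\ge i}=b'\circ h_c\circ a$, and change variables by $y=a(x)$ and $y+v=a(x')$. Keep only $y\in B_c(3)$ and $|v|\le3\sigma_i$. Then $h_c$ sends the pair to $(w,w+e^{\eps_i\zeta_c}v)$, where $w=h_c(y)$. By \eqref{eq.affine}, the law of $(w,\zeta_c)$ is at least $2^{-d}$ times the product of the uniform law on $y+\eps_i\sigma_i[-\frac12,\frac12]^d$ with the law of $\zeta_c$. Integrating over $y$, we find
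\[
\|\Psi\|^2-\|K_i\Psi\|^2\ge\kappa\sum_{c\in\cC_i}\EE\int_{B_c(2)}\int\Var_\zeta\Phi_w(e^{\eps_i\zeta}v)\,dv\,dw,
\]
where $\Phi_w(v)=\Psi(b(w),b'(w+v))$ is supported in $\{|v|\le2\sigma_i\}$. By \eqref{eq.linear}, and since $b(B_c(2))\supset B_c(1)$, the right side is at least $\kappa\eps_i^2\|\Psi\|^2$.
\end{proof}

\section{Estimates on almost closed trajectories}\label{sec.loops}

Let $X$ and $X'$ be two copies of the stationary chain with index $j\le\infty$, independent given $\omega$. For $a,b\in\Z$ and $\delta,\delta'>0$, define
\[
L(a,b;\delta,\delta')=(\delta\delta')^{-d}\,\PP\big(\dist(X_a,X'_0)<\delta,\ \dist(X'_b,X_0)<\delta'\big).
\]
We think of this event as a loop made of two arcs, and call the loop \textbf{balanced} if $a+b=0$. By stationarity,
\[
L(a,b;\delta,\delta')=L(b,a;\delta',\delta)=L(-a,-b;\delta',\delta).
\]

\subsection{Unbalanced loops}

Let $A(n,J)$ be the least number $\ge1$ that bounds $L(a,b;\delta,\delta')$ whenever $a+b\ne0$, $|a|+|b|\le n$ and $\delta,\delta'\ge\sigma_J$. Taking $b=0$ and $\delta'=2\delta$ shows that
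\begin{equation}\label{eq.return}
\PP(\dist(X_s,X_t)<\delta)\le C\delta^dA(|s-t|,J)\qquad\text{for }s\ne t,\ \delta\ge\sigma_J.
\end{equation}

\begin{proposition}\label{prop.loop}
Uniformly in $f$ and $j$, for $n\geq 1$ and $J\geq j_0$,
\[
A(n,J)\le\exp\big(C\log(2n)\,(\log(2n)+J^{1/5})\big).
\]
In particular, $A(\Lambda_J,J)\le Q_J$.
\end{proposition}

The proof cuts the loop at one point. Fix $1\le t\le a$. Let $\rho$ be the distance from $X_t$ to the endpoints of all the other steps of the two arcs, with $\rho=\infty$ if there are none.

\begin{lemma}\label{lem.cut}
Let $\cA(x)$ be a condition on a point $x$, on $X_0,\dots,X_{t-1}$ and on the arc of $X'$. For $i\ge j_0$,
\[
\PP\big(\cA(X_t),\ \rho\ge20\sigma_i,\ \dist(X_a,X'_0)<\delta\big)\le\Lambda_i\Big(\frac{\delta}{\sigma_i}\Big)^d\,\PP\big(\cA(x)\text{ for some }x\in B(X_t,4\sigma_i)\big).
\]
If instead $\cA$ is a condition on $X_t,\dots,X_a$ and on the arc of $X'$, then
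\[
\PP\big(\cA,\ \rho\ge20\sigma_i,\ \dist(X'_b,X_0)<\delta'\big)\le\Lambda_i\Big(\frac{\delta'}{\sigma_i}\Big)^d\,\PP(\cA).
\]
\end{lemma}

\begin{proof}
Fix $c\in\cC_i$ and add the condition $X_t\in B_c(1)$. Since $\rho\ge20\sigma_i$, no other step meets $c$. Let $Y$ and $Y'$ be the positions just before and just after $h_c$ in step $t$. They lie in $B_c(2)$.

Condition on $X'_0$ and on all the variables, except the $\xi_c$ used at step $t$. By \eqref{eq.affine}, the pair $(Y,Y')$ then has density at most $\Lambda_i\sigma_i^{-d}$ on $B_c(2)^2$. Delete $h_c$ from all the other steps. The arc of $X'$ is now fixed, the points $X_0,\dots,X_{t-1}$ become functions of $Y$, and $X_t,\dots,X_a$ become functions of $Y'$. These functions preserve $m$. The deletion does not change a piece of trajectory that does not meet $c$.

The first event therefore implies $Y\in F$ and $Y'\in G$, where:
\begin{itemize}
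\item $G$ is defined by $\dist(X_a,X'_0)<\delta$, so $m(G)\le C\delta^d$;
\item $F$ is the set of points of $B_c(2)$ for which neither the steps before $t$ nor the arc of $X'$ meet $c$, and $\cA(x)$ holds for some $x\in B_c(1)$.
\end{itemize}
Its probability is thus at most $\Lambda_i(\delta/\sigma_i)^d\,\PP(Y\in F)$. If $Y\in F$, then the true trajectories satisfy $X_t\in B_c(3)$ and $\cA(x)$ for some $x\in B(X_t,4\sigma_i)$. Summing over $c$ gives the first inequality. For the second, exchange the roles of $Y$ and $Y'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.loop}]
By symmetry assume $a\ge|b|$, and take $t=\lceil a/2\rceil$. The part of the loop event on which $\rho\ge20\sigma_{j_0}$ has probability at most $C(\delta\delta')^d$. This is Lemma \ref{lem.cut} with $\cA=\{\dist(X'_b,X_0)<\delta'\}$.

Suppose next that $20\sigma_i\le\rho<40\sigma_i$, with $j_0\le i\le J$. We distinguish three cases, according to the endpoint nearest to $X_t$.

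\smallskip
(i) \emph{It is $X_s$ with $s<t$.} Take $\cA(x)=\{\dist(x,X_s)<40\sigma_i,\ \dist(X'_b,X_0)<\delta'\}$. The point $X'_b$ is independent of $X$. So Lemma \ref{lem.cut} and \eqref{eq.return} bound the contribution to $L$ by $\Lambda_JA(t-s,J)$.

(ii) \emph{It is $X_s$ with $s>t$.} In the same way, the second inequality of the lemma gives $\Lambda_JA(s-t,J)$.

(iii) \emph{It is $X'_s$.} The loop splits into two loops. Taking either of them as $\cA$, we bound the contribution by each of the two numbers
\[
\Lambda_J\,L(t,b-s;44\sigma_i,\delta')\qquad\text{and}\qquad\Lambda_J\,L(a-t,s;\delta,40\sigma_i).
\]
Since $(t+b-s)+(a-t+s)=a+b\ne0$, one of these loops is unbalanced. We use that one.

\smallskip
Finally, suppose $\rho<20\sigma_J$. Then we simply bound the probability by that of the corresponding event $\cA$, with $i=J$. This gives the same estimates, because $\sigma_J\le\min(\delta,\delta')$.

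All the loops that appeared have total length at most $\frac56(a+|b|)$. Summing over $i$ and $s$, we get $A(n,J)\le n\Lambda_JA(5n/6,J)$. We iterate this $C\log(2n)$ times.
\end{proof}

\subsection{Balanced loops and the Hilbert--Schmidt norm}

Let $j<\infty$ and $n_j=\lceil j^2\eps_j^{-2}\rceil$. Note that $n_j\le\Lambda_j$.

\begin{proposition}\label{prop.hs}
$\EE\,\|P_j^{n_j+1}\|_{HS}^2\le Q_j$.
\end{proposition}

\begin{proof}
Write $n=n_j$ and $P_j=UR$, where $U$ is the composition with $h_{\le j}f$ and $R$ is the average over the finer levels. Then
\[
\|P_j^{n+1}\|^2_{HS}=\operatorname{Tr}\big(R^*R\,(P_j^{n-1}U)\,RR^*\,(P_j^{n-1}U)^*\big).
\]
By \eqref{eq.kernel}, the kernels of $R^*R$ and $RR^*$ are at most $\Lambda_j\sigma_j^{-d}\one\{\dist\le\sigma_j/5\}$. It is therefore enough to prove that
\begin{equation}\label{eq.balanced}
\PP\big(\dist(X_0,X'_0)<\sigma_j,\ \dist(X_n,X'_n)<\sigma_j\big)\le Q_j\sigma_j^{2d}.
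\end{equation}
After a shift of time in $X'$, this is a balanced loop.

Let $r$ be the least distance between two of the points $X'_1,\dots,X'_n$. By \eqref{eq.return},
\begin{equation}\label{eq.r}
\PP\big(\dist(X_0,X'_0)<\sigma_j,\ r<\delta\big)\le Q_j\sigma_j^d\delta^d\qquad\text{for }\delta\ge\sigma_j.
\end{equation}
So we may assume $r\ge40\sigma_j$. Let $i\in[j_0,j]$ be the least level with $40\sigma_i\le r$.

Suppose first that $\dist(X_t,X'_t)<\sigma_i$ for all $1\le t\le n$. Apply Lemma \ref{lem.refresh}, with one group for each time, and condition on the levels $<i$. At each step the pair is moved by $h_{<i}f\times h_{<i}f$, which acts unitarily on $L^2(M\times M)$, and then by $K_i$. By Lemma \ref{lem.pair}, for each $i$ this case has probability at most $e^{-\kappa\eps_i^2n}\le e^{-\kappa j^2}$, which is enough.

Otherwise, fix $t$ with $\dist(X_t,X'_t)\ge\sigma_i$, and cut the loop at $X_t$ as in the previous proof. The case $\rho\geq 20\sigma_{j_0}$ and cases (i) and (ii) are unchanged. In case (iii) with $s\ne t$, both smaller loops are unbalanced. All these contribute at most $Q_j\sigma_j^{2d}$.

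It remains to consider the case where the nearest endpoint is $X'_t$. Then $\rho\ge\sigma_i$, so $\rho\ge\sigma_{j_0}$ or $r<80\rho$. In both cases $r<C\rho$. If $\rho<20\sigma_j$, we conclude by \eqref{eq.r}. If $20\sigma_l\le\rho<40\sigma_l$ with $j_0\leq l\leq j$, we apply Lemma \ref{lem.cut} to $\cA=\{\dist(X_0,X'_0)<\sigma_j,\ r<C\sigma_l\}$, and then use \eqref{eq.r}. Summing over the times and the levels proves \eqref{eq.balanced}.
\end{proof}

Put $N=3dj(n_j+1)$, so that $N\le\Lambda_j$.

\begin{corollary}\label{cor.net}
With probability at least $1-j^{-4}$, the images of the unit ball of $L^2$ by $P_j^N$ and by $(P_j^*)^N$ can each be covered by $e^{Q_j}$ sets of diameter $\sigma_j^{2d}$.
\end{corollary}

\begin{proof}
With this probability, $H=\|P_j^{n_j+1}\|_{HS}^2\le Q_j$. The operator $P_j^{n_j+1}$ is the sum of one of norm at most $1/2$ and one of rank at most $4H$. So $P_j^N$ is the sum of an operator of norm at most $\sigma_j^{3d}$ and one of rank at most $12djH$. The same is true of its adjoint. It remains to cover a ball in a space of that dimension.
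\end{proof}

\section{Mixing of the partially frozen chains}\label{sec.gap}

The goal of this section is to prove the following theorem.

\begin{theorem}\label{thm.gap}
There are integers $\tau_j\le\exp(Cj^{2/5})$ such that almost surely, for all large $j$, the density of $P_j^n$ satisfies
\[
\|P_j^n(\cdot,\cdot)-1\|_\infty\le\sigma_j\qquad\text{for all }n\ge\tau_j.
\]
\end{theorem}

Fix a large $j$. For two measurable sets $A^-$ and $A^+$, put
\[
\chi^-=\one_{A^-}(X_{-N}),\qquad\chi^+=\one_{A^+}(X_{N+1}),\qquad \mathsf e=\mathbf P(\chi^-\ne\chi^+).
\]
We will bound $\mathsf e$ from below, for all $A^\pm$ at once. It is enough to consider sets in a countable dense family, so no question of measurability arises.

Let $Z$ be the position at some stage of step $1$, and let $u^\pm(Z)=\mathbf E[\chi^\pm\mid Z]$. The past and the future are independent given $Z$, so
\[
\mathsf e=\int u^-(1-u^+)+u^+(1-u^-)\ge\int\min(u^\pm,1-u^\pm)\ge\tfrac12\,\mathbf E|\chi^\pm-u^\pm(Z)|.
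\]
Let $A=\{P_j^N\one_{A^+}>1/2\}$. We conclude that
\begin{equation}\label{eq.close}
\text{$\chi^\pm$, $\one_A(X_1)$ and all the $u^\pm(Z)$ are within $C\mathsf e$ of each other in $L^1(\mathbf P)$.}
\end{equation}

For $j_0\le i\le j$, let $u_i^-$ be the function $u^-$ at the stage just before $h_i$, and let $u_i^+$ be the function $u^+$ at the stage just after $h_i$. By \eqref{eq.close},
\begin{equation}\label{eq.match}
\int|u_i^+\circ h_i-u_i^-|\,dm\le C\mathsf e.
\end{equation}

\subsection{Almost invariant sets have little boundary}

Fix $\theta>0$ such that, for all $i\geq j_0$, every ball of radius $\sigma_i/2$ has measure greater than $2\theta\sigma_i^d$. Call $c\in\cC_i$ \textbf{active} for $A^\pm$ if $\osc(u_i^+;B_c(4))\ge\theta\sigma_i^d/2$.

\begin{proposition}\label{prop.active}
Let $j_0\le i\le j$. With probability at least $1-Cj^{-4}$, for all sets $A^\pm$, the number of active cells of level $i$ is at most $Q_j(1+\mathsf e\,\sigma_i^{-d})$.
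\end{proposition}

\begin{proof}
Write $\sigma=\sigma_i$. For a pair $v=(v^-,v^+)$ of functions, define its \textbf{mismatch} at $c\in\cC_i$ as
\[
\sigma^{-d}\int_{B_c(9)}|v^+\circ h_i-v^-|\,dm.
\]
Write $h_i=b\circ h_c\circ a$, and apply Lemma \ref{lem.translation} to $v^+\circ b$ and $v^-\circ a^{-1}$. We obtain $\eta=\kappa\eps_i\le\theta/8$ with the following property.
\begin{quote}
$(*)$ Fix $v$ with $\osc(v^+;B_c(4))\ge\theta\sigma^d/4$, and fix all the variables but $\xi_c$. Then the mismatch at $c$ is at least $8\eta$ with probability at least $1/4$.
\end{quote}
We cannot apply $(*)$ to the pair $u_i=(u_i^-,u_i^+)$, which depends on $\xi_c$. We will remove this dependence on a sparse set of cells.

\smallskip
\emph{Step 1: a sparse set of cells.} For $S\subset\cC_i$, let $\ell(c,S)$ be the sum of the $\mathbf P$-probabilities of the following two events:
\begin{itemize}
\item in step $1$ the position just after $h_i$ is in $B_c(10)$, and one of the steps $2,\dots,N+1$ meets a cell of $S$;
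\item in step $1$ the position just before $h_i$ is in $B_c(10)$, and one of the steps $-N+1,\dots,0$ meets a cell of $S$.
\end{itemize}
This number does not depend on the variables of the cells of $S$. Call $c$ \textbf{recurrent} if $\ell(c,\{c\})>\eta\sigma^d/2$. By \eqref{eq.return}, $\EE\sum_c\ell(c,\{c\})\le Q_j\sigma^d$. So with probability at least $1-j^{-4}$ there are at most $Q_j$ recurrent cells.

Let $S$ contain each cell of $\cC_i$ with probability $p$, independently of the other cells and of $\omega$. Call $c\in S$ \textbf{clean} if $\ell(c,S)\le\eta\sigma^d$ and no other cell of $S$ lies in $B_c(30)$. A step meets boundedly many cells of level $i$, so $\sum_{c'}\ell(c,\{c'\})\le CN\sigma^d$. If $c$ is not recurrent, Markov's inequality gives
\begin{equation}\label{eq.clean}
\PP(c\text{ is not clean}\mid\omega,\ c\in S)\le Cp+CNp/\eta\le1/100,
\end{equation}
once we choose $p=\kappa\eta/N$. Note that $1/p\le\Lambda_j$.

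\smallskip
\emph{Step 2: the union bound.} Let $\omega'$ be obtained from $\omega$ by drawing again the variables of the cells of $S$. It has the same law as $\omega$. Given $(S,\omega')$, the clean cells are determined, and the original variables of the cells of $S$ are still independent and uniform.

Let $u'_i$ be the pair defined as $u_i$ is, with the same sets $A^\pm$, but using $\omega'$. Its components are the images of the indicators by the $N$-th powers of the chain of $\omega'$ and of its reverse, followed by fixed contractions. By Corollary \ref{cor.net}, outside an event of probability $j^{-4}$, there is a set $\mathcal N$ of at most $e^{Q_j}$ pairs, depending only on $\omega'$, such that every $u'_i$ is within $\eta\sigma^d$ in $L^1$ of some $v\in\mathcal N$.

The trajectories for $\omega$ and $\omega'$ agree until they meet $S$. Therefore this $v$ satisfies
\begin{equation}\label{eq.approx}
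\int_{B_c(10)}|u_i^+-v^+|+|u_i^--v^-|\le2\eta\sigma^d\qquad\text{for every clean }c.
\end{equation}

Fix $(S,\omega')$ and $v\in\mathcal N$. Let $I(v)$ be the set of clean cells with $\osc(v^+;B_c(4))\ge\theta\sigma^d/4$. The mismatch of $v$ at a clean cell involves no other cell of $S$, so these mismatches are independent. By $(*)$ and Hoeffding's inequality, at least $\#I(v)/8$ of them are $\ge8\eta$, except with probability $e^{-\#I(v)/32}$. We take the union over the $v\in\mathcal N$ with $\#I(v)\ge32\log(j^4\#\mathcal N)$. Outside an event of probability $j^{-4}$, every $v\in\mathcal N$ then satisfies
\[
\#I(v)\le Q_j+8\,\#\{c\text{ clean}:\text{ the mismatch of $v$ at $c$ is at least }8\eta\}.
\]

Now take any $A^\pm$ and the corresponding $v$. By \eqref{eq.approx}, the clean active cells belong to $I(v)$. For the same reason, $u_i$ has mismatch at least $6\eta$ at each cell counted on the right. Using \eqref{eq.match}, we conclude that with probability at least $1-2j^{-4}$,
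\begin{equation}\label{eq.cleanactive}
\#\{\text{clean active cells}\}\le Q_j(1+\mathsf e\,\sigma^{-d})\qquad\text{for all }A^\pm.
\end{equation}

\smallskip
\emph{Step 3: removing $S$.} Fix $\omega$, and suppose that some $A^\pm$ have $\nu\ge100/p$ active cells that are not recurrent. By Chebyshev's inequality, at least $p\nu/2$ of them lie in $S$, with probability at least $0.9$. By \eqref{eq.clean}, at most $p\nu/4$ of them lie in $S$ without being clean, also with probability at least $0.9$.

If $p\nu/4$ exceeds the right side of \eqref{eq.cleanactive}, then \eqref{eq.cleanactive} fails with conditional probability at least $1/2$. The set of such $\omega$ therefore has probability at most $4j^{-4}$. Adding the recurrent cells finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm.gap}}

Let $\mu=\min(m(A),1-m(A))$. For $r\le\sigma_{j_0}$ put
\[
\Per_r(A)=r^{-d}\,(m\times m)\{(x,y)\in A\times A^c:\dist(x,y)<r\}.
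\]
We use the isoperimetric inequality in the form
\begin{equation}\label{eq.iso}
\Per_r(A)\ge\kappa\min(\mu,\ r\mu^{1-1/d}).
\end{equation}
Indeed, a mollification $u$ of $\one_A$ at scale $r/2$ satisfies $\|u-\one_A\|_1+r\|\nabla u\|_1\le C\Per_r(A)$. If $\|u-\one_A\|_1\le\mu/8$, then for $1/4<t<3/4$ the set $\{u>t\}$ and its complement have measure at least $\mu/2$. The coarea formula and the usual isoperimetric inequality on the connected manifold $M$ then give $\|\nabla u\|_1\ge\kappa\mu^{1-1/d}$.

By the Borel--Cantelli lemma, almost surely, for all large $j$ the conclusion of Proposition \ref{prop.active} holds for every $i\in[j_0,j]$. We assume this from now on.

\begin{lemma}\label{lem.per}
We have $\Per_{\sigma_{j+1}}(A)\le Q_j\mathsf e$, and $\Per_{\sigma_i}(A)\le Q_j(\mathsf e+\sigma_i^d)$ for $j_0\le i\le j$.
\end{lemma}

\begin{proof}
The \textbf{minority} of a cell $c$ is the smaller of the sets $A\cap B_c(3)$ and $A^c\cap B_c(3)$. Let $\mu_c$ be its measure.

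The level $j+1$ is not frozen. For $c\in\cC_{j+1}$, write $g_1=b\circ h_c\circ a$, and let $u^-$ be taken at the position $X_0$. We apply Lemma \ref{lem.translation} to $\one_A\circ b$ and $u^-\circ a^{-1}$, noting that $\osc(\one_A\circ b;B_c(5))\ge\mu_c$. Summing over $c$ and using \eqref{eq.close},
\[
\kappa\eps_{j+1}\sum_{c\in\cC_{j+1}}\mu_c\le\mathbf E|\one_A(X_1)-u^-(X_0)|\le C\mathsf e.
\]
This gives the first bound, since two points at distance less than $\sigma_{j+1}$ lie in a common ball $B_c(3)$.

For $l\le j$, call $c\in\cC_l$ \textbf{mixed} if $\mu_c\ge\theta\sigma_l^d$. In that case $\osc(\one_A\circ h_{>l};B_c(4))\ge\theta\sigma_l^d$. So either $c$ is active, or
\[
\mathbf E\int_{B_c(4)}|u_l^+-\one_A\circ h_{>l}|\ge\theta\sigma_l^d/2.
\]
By \eqref{eq.close}, the second alternative holds for at most $C\mathsf e\,\sigma_l^{-d}$ cells.

Let $F$ be the union of the balls $B_c(3)$ of the mixed cells of levels $i,\dots,j$, and of the minorities of the cells of level $j+1$. By Proposition \ref{prop.active}, $m(F)\le Q_j(\mathsf e+\sigma_i^d)$.

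Take $x,y\notin F$ with $\dist(x,y)<\sigma_i$. For $i\le l\le j+1$ choose $c_l,c'_l\in\cC_l$ with $x\in B_{c_l}(1)$ and $y\in B_{c'_l}(1)$. The balls $B_{c_l}(3)$ are nested, and so are the balls $B_{c'_l}(3)$. The two balls of level $i$ both contain $B(y,\sigma_i)$. No cell of level $\leq j$ among these is mixed. By the choice of $\theta$, the same set, $A$ or $A^c$, is the majority in all these balls. So $x$ and $y$ both belong to it. Hence $\Per_{\sigma_i}(A)\le Cm(F)$.
\end{proof}

Let $i\ge j_0$ be the least level such that $Q_j\sigma_i\le\frac\kappa2\mu^{1/d}$, with $Q_j$ as in Lemma \ref{lem.per} and $\kappa\leq 1$ as in \eqref{eq.iso}. Since $d\ge2$, the term $Q_j\sigma_i^d$ is at most half of the right side of \eqref{eq.iso} for $r=\sigma_i$. If $i\le j$, we compare \eqref{eq.iso} with Lemma \ref{lem.per} at $r=\sigma_i$. If $i>j$, we compare them at $r=\sigma_{j+1}$. In both cases $\mu\le Q_j\mathsf e$, with a larger $Q_j$. By \eqref{eq.close}, $|m(A)-m(A^+)|\le C\mathsf e$, and so
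\begin{equation}\label{eq.expansion}
\min(m(A^+),1-m(A^+))\le Q_j\mathsf e\qquad\text{for all }A^\pm.
\end{equation}

Let $T=P_j^{2N+1}$. Given $A^+$, put $w=T\one_{A^+}$ and choose $A^-=\{w>1/2\}$. Then
\[
\mathsf e=\int\min(w,1-w)\le2\int w(1-w)=2\,\langle T^*T\one_{A^+},\one_{M\setminus A^+}\rangle.
\]
Cheeger's inequality, in the form of Lawler and Sokal \cite{ls}, states that a self-adjoint Markov operator $W$ on a probability space has spectral gap at least $\Phi^2/8$, where
\[
\Phi=\inf_E\frac{\langle W\one_E,\one_{E^c}\rangle}{m(E)\,m(E^c)}.
\]
For $W=T^*T$, \eqref{eq.expansion} gives $\Phi\ge1/Q_j$. Hence $P_j^n$ has norm at most $2e^{-n/Q_j}$ on the functions of zero average. Using \eqref{eq.kernel} for the first and the last step,
\[
\|P_j^{n+2}(\cdot,\cdot)-1\|_\infty\le\Lambda_j\sigma_j^{-d}e^{-n/Q_j}.
\]
This proves Theorem \ref{thm.gap}. \qed

\section{Removing the noise: proof of Theorem \ref{thm.mixing}}\label{sec.mixing}

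\begin{lemma}\label{lem.remove}
Let $j$ be large and $n\le\exp(j^{4/9})$. For every measurable $\Psi:M^{n+1}\to[-1,1]$,
\[
\EE\,\Big|\int\Psi(x,gx,\dots,g^nx)\,dm(x)-\mathbf E\,\Psi(X_0,\dots,X_n)\Big|^2\le\sigma_j,
\]
where $X$ is the chain $P_j$ whose frozen variables are those of $g$.
\end{lemma}

\begin{proof}
Expand the square. Each of the terms is the expectation of $\Psi\otimes\Psi$ for two trajectories with independent initial points. The terms differ only in the way the variables of levels $>j$ are shared between the steps.

By Lemma \ref{lem.refresh}, with one group for each step, they agree on the event that the $2n$ endpoints are $32\sigma_{j+1}$-separated. For two endpoints of the same trajectory we use \eqref{eq.return}. Endpoints of different trajectories are independent. So the complement of this event has probability at most
\[
Cn^2A(n,j)\,\sigma_j^d\le\exp(Cj^{8/9})\,\sigma_j^2.\qedhere
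\]
\end{proof}

\subsection*{Decay of correlations}

For large $n$ let $j=\lfloor\kappa(\log n)^{5/2}\rfloor$, with $\kappa$ small. Then $\tau_j\le n\le\exp(j^{4/9})$. Fix a partition $\mathcal D_j$ of $M$ into at most $C\sigma_j^{-1/10}$ sets of diameter at most $\sigma_j^{1/(10d)}$. By Lemma \ref{lem.remove},
\[
\EE\sum_{D,D'\in\mathcal D_j}\big|m(D\cap g^{-n}D')-\langle\one_D,P_j^n\one_{D'}\rangle\big|\le C\sigma_j^{3/10}.
\]
Every positive power of $\sigma_j$ is summable over $n$. By the Borel--Cantelli lemma and Theorem \ref{thm.gap}, almost surely, for all large $n$,
\[
\sum_{D,D'\in\mathcal D_j}\big|m(D\cap g^{-n}D')-m(D)\,m(D')\big|\le\sigma_j^{1/10}.
\]
Replacing $\varphi$ and $\psi$ by their averages on the elements of $\mathcal D_j$ costs $C\|\varphi\|_\alpha\|\psi\|_\alpha\sigma_j^{\alpha/(10d)}$. This proves item 1.

\subsection*{Multiple mixing and the central limit theorem}

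We now take $j=\lceil(\log n)^{9/4}\rceil$. Then Lemma \ref{lem.remove} applies, $\tau_j=n^{o(1)}$, and $\sigma_j$ decays faster than any power of $n$. By the Borel--Cantelli lemma, for any given family of polynomially many functions $\Psi$ for each $n$, almost surely the averages of $\Psi$ for $g$ and for $P_j$ differ by less than any power of $1/n$. We first consider observables in a countable family of smooth functions.

Take a product of $r+1$ observables at times $0=t_0<\dots<t_r=n$. The largest gap between consecutive times is at least $n/r\ge\tau_j$. By Theorem \ref{thm.gap}, the average for $P_j$ factors at this gap, up to an error $O(\sigma_j)$. So the average for $g$ factors as well, up to an error that tends to $0$ uniformly in $t_1,\dots,t_{r-1}$. Induction on $r$ and density give item 2.

Let $\varphi$ have zero average, and let $S_n$ denote its sum along $n$ steps. Cut $[0,n)$ into blocks of length $\ell=\lfloor n^{1/4}\rfloor$, separated by gaps of length $\tau_j$, and a remainder of length $O(\ell)$. For the chain $P_j$ we have the following.
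\begin{itemize}
\item By Theorem \ref{thm.gap}, the sum over the gaps has variance $O(n\tau_j^2/\ell+n^2\sigma_j)=o(n)$.
\item By the same theorem, the sums over the blocks are within $n\sigma_j$, in total variation, of independent and identically distributed variables. They are of size $O(\ell)=o(\sqrt n)$.
\item By the comparison with $g$ and by item 1, $\mathbf ES_\ell^2/\ell\to D(\varphi)$.
\end{itemize}
Lindeberg's theorem shows that $S_n/\sqrt n$, for $P_j$, converges to the Gaussian of variance $D(\varphi)$. We transfer this to $g$ by comparing the characteristic functions at rational points; the laws are tight by item 1.

Finally, item 1 gives $\|S_n(\varphi-\varphi')\|_2\le C(g,\alpha)\sqrt n\,\|\varphi-\varphi'\|_{\alpha/2}$ for functions of zero average. A countable family of smooth functions approximates every $\alpha$-H\"older function in this norm. This proves item 3. \qed

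\section{Positive metric entropy: proof of Theorem \ref{thm.entropy}}\label{sec.entropy}

In this section $f$ is of class $C^2$, and constants may depend on $f$. Let $\lambda\ge2$ bound the Lipschitz constants of all the maps $g^{\pm1}$. We write $x_t=g^t(x)$. Lemma \ref{lem.pair} makes dynamical balls small for as long as the orbit does not come back close to itself. We will show that doubling the time then loses very little.

For a large integer $q$, put $n=2^q$ and $s_q=\sigma_{q^3}$. Call $x$ \textbf{$q$-good} if the points $x_1,\dots,x_{2n-1}$ are $\sqrt{s_q}$-separated. By \eqref{eq.return} and Proposition \ref{prop.loop},
\begin{equation}\label{eq.good}
(\PP\times m)(x\text{ is not $q$-good})\le e^{Cq^2}s_q^{d/2}\le2^{-q^2}.
\end{equation}

Fix a large $q_0$. Let $\Gamma_{q_0}(x)$ be the set of $y$ with $\dist(x_t,y_t)<s_{q_0}$ for $0\le t<2^{q_0}$. For $q\geq q_0$, let $\Gamma_{q+1}(x)$ be the set of $y$ such that:
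\begin{itemize}
\item $y\in\Gamma_q(x)$, $y_n\in\Gamma_q(x_n)$ and $\dist(x_n,y_n)<s_q$;
\item if $x$ is $q$-good, then $y_1,\dots,y_{2n-1}$ are $\frac12\sqrt{s_q}$-separated.
\end{itemize}
Membership in $\Gamma_q(x)$ involves only the times $0,\dots,n-1$. It holds whenever the two orbits stay $s_q$-close at these times. Define
\[
\beta_q(x)=\sup_{r,r'>0}\ (rr')^{-d/2}\,m\{y\in\Gamma_q(x):\dist(x,y)<r,\ \dist(x_{n-1},y_{n-1})<r'\}.
\]
Then $\kappa\lambda^{-dn}\le\beta_q\le C$, and $m(\Gamma_q(x))\le C\beta_q(x)$.

Up to a constant factor, the supremum may be taken over a fixed set of $Cn^{12}$ pairs $(r,r')$. Indeed, we may assume that the radii are dyadic, bounded, and have ratio between $\kappa\lambda^{-n}$ and $C\lambda^n$. If they are both at most $Ce^{-n^6}$, then the condition $y\in\Gamma_q(x)$ is automatic. Moreover, by \eqref{eq.modulus}, $\dist(x_{n-1},y_{n-1})$ is then within a factor $2$ of $|Dg^{n-1}(x)(y-x)|$. By homogeneity of the linear map, radii smaller than $e^{-2n^6}$ are not needed.

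\begin{lemma}\label{lem.doubling}
There are non-negative functions $W$ and $W_q$ of $(h,x)$, with averages at most $Cq_0$ and $Cq$, such that
\[
\log\beta_{q_0}(x)\le-\kappa\,2^{q_0}\eps_{q_0^3}^2+W,\qquad\log\beta_{q+1}(x)\le\log\beta_q(x)+\log\beta_q(x_n)+W_q.
\]
The constants do not depend on $q_0$.
\end{lemma}

\begin{proof}
By \eqref{eq.good} and the bounds on $\beta_q$, the points that are not good contribute at most $Cn2^{-q^2}$ to the averages. So we consider only good points. Let $i=q^3$.

Take first $q=q_0$ and fix $(r,r')$. We apply Lemmas \ref{lem.refresh} and \ref{lem.pair} to the orbits of $x$ and $y$, as in the proof of Proposition \ref{prop.hs}. The indicators of $\{\dist<r\}$ and $\{\dist<r'\}$ have norms at most $Cr^{d/2}$ and $Cr'^{d/2}$ in $L^2(M\times M)$. Summing over the $Cn^{12}$ pairs, the integral of $\beta_{q_0}$ over the good points is at most $Cn^{12}e^{-\kappa n\eps_i^2}$. Jensen's inequality gives the first claim.

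For the second, fix a pair $(r,r')$ in the definition of $\beta_{q+1}$. Choose $c\in\cC_i$ with $x_n\in B_c(1)$. Let $Y$ and $Y'$ be the positions of the orbit of $x$ just before and just after $h_c$ in step $n$. For $y\in\Gamma_{q+1}(x)$, the corresponding positions are $Y+v$ and $Y'+e^{\eps_i\zeta_c}v$, with $|v|\le3\sigma_i$. Among the steps $1,\dots,2n-1$ of the two orbits, only step $n$ meets $c$.

Let $E^-$ be the set of $v$ with $|v|\leq 3\sigma_i$ such that the past of $Y+v$ does not meet $c$ in the steps $1,\dots,n-1$, and satisfies $y\in\Gamma_q(x)$ and $\dist(x,y)<r$. Define $E^+$ in the same way from the future of $Y'+v$, with the conditions $y_n\in\Gamma_q(x_n)$ and $\dist(x_{2n-1},y_{2n-1})<r'$. These sets are determined by $Y$, $Y'$ and the variables of the other cells. The measure that we must estimate is at most $I(\zeta_c)$, where
\[
I(\zeta)=\operatorname{Leb}\big(E^-\cap e^{-\eps_i\zeta}E^+\big).
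\]

By the definition of $\beta_q$, for every $s>0$,
\[
\operatorname{Leb}(E^-\cap\{|v|\le s\})\le C\beta_q(x)(rs)^{d/2},\qquad\operatorname{Leb}(E^+\cap\{|v|\le s\})\le C\beta_q(x_n)(sr')^{d/2}.
\]
The group acts transitively on $\R^d\setminus\{0\}$, so for random $\zeta$ the vector $e^{\eps_i\zeta}v$ has density at most $C(\eps_i|v|)^{-d}$. Hence each dyadic shell $\{s/2<|v|\le s\}$ contributes at most $C\eps_i^{-d}\beta_q(x)\beta_q(x_n)(rr')^{d/2}$ to the average $\bar I$ of $I(\zeta)$. The ball of radius $\lambda^{-2n}\min(r,r')$ obeys the same bound, because of its volume. Vectors longer than $C\lambda^n\min(r,r')$ do not contribute. Therefore
\[
\bar I\le Cn\,\eps_i^{-d}\beta_q(x)\beta_q(x_n)(rr')^{d/2}.
\]

By \eqref{eq.affine}, given $Y$ and the variables of the other cells, the law of $(Y',\zeta_c)$ is at most $2^d$ times the product of the uniform law on $Y+\eps_i\sigma_i[-2,2]^d$ with the law of $\zeta_c$. So the ratio $I(\zeta_c)/\bar I$ has conditional expectation at most $2^d$. The events $\{Y\in B_c(2)\}$ have bounded overlap, so after summing over $c$ its average is at most $C$. We sum over the pairs $(r,r')$ and apply Jensen's inequality. The second claim follows, since $\log(Cn^{13}\eps_i^{-d})\le Cq$.
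\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.entropy}]
Let $\mathcal Q_q$ be a partition into at most $e^{Cq^3}$ sets of diameter less than $s_q$. Let $\mathcal G_q$ be the partition into the $q$-good points and the others. Define
\[
\mathcal P_{q_0}=\bigvee_{0\leq t<2^{q_0}}g^{-t}\mathcal Q_{q_0},\qquad\mathcal P_{q+1}=\mathcal P_q\vee g^{-2^q}\mathcal P_q\vee g^{-2^q}\mathcal Q_q\vee\mathcal G_q.
\]
By induction, the element of $\mathcal P_q$ that contains $x$ lies in $\Gamma_q(x)$. Hence $H_m(\mathcal P_q)\ge-\int\log\beta_q\,dm-C$. On the other hand,
\[
2^{-q}H_m(\mathcal P_q)\le2^{-q}H_m\Big(\bigvee_{0\leq t<2^q}g^{-t}\mathcal Q_{q_0}\Big)+C\sum_{l\ge q_0}l^32^{-l}.
\]
Letting $q\to\infty$ and using Lemma \ref{lem.doubling}, we obtain
\[
h_m(g)\ge\kappa\exp(-2q_0^{3/5})-R(h),\qquad\text{with }R\ge0\text{ and }\EE R\le Cq_0^32^{-q_0}.
\]
By Markov's inequality, $\PP(h_m(g)=0)\le Cq_0^32^{-q_0}\exp(2q_0^{3/5})$. This tends to $0$ as $q_0\to\infty$.
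\end{proof}

\section{Diffusion of the momentum: proof of Theorem \ref{thm.standard}}\label{sec.diffusion}

Items 1 and 2 follow from Theorems \ref{thm.mixing} and \ref{thm.entropy}. To see that the variance in item 3 is positive, we need mixing on a covering space.

\begin{proposition}\label{prop.cover}
Let $\hat M\to M$ be a connected finite covering, and suppose that $f$ is a homeomorphism with a lift $\hat f$. Let $\hat h$ be the lift of $h$ close to the identity. Then $\hat h\circ\hat f$ is almost surely mixing.
\end{proposition}

\begin{proof}
The lifts of a cell share their variables, so Theorem \ref{thm.mixing} does not apply directly, but its proof does. Say that a lifted trajectory meets a cell when its projection does. Lemma \ref{lem.refresh} and \eqref{eq.return} are applied to the projections.

The transition densities of the lifted chain are at most the degree of the covering times those of $P_j$. So it satisfies the upper bound in \eqref{eq.kernel}, Proposition \ref{prop.hs} and Corollary \ref{cor.net}.

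In Proposition \ref{prop.active}, call a cell active if one of its lifts is, and define $I(v)$ in the same way. Compute the mismatch and $\ell(c,S)$ over the full preimages of the balls. Property $(*)$ holds by Lemma \ref{lem.translation} on one sheet, and the rest of the proof is unchanged.

Lemma \ref{lem.per} and \eqref{eq.iso} are then used on the connected manifold $\hat M$. This gives Theorem \ref{thm.gap} for the lifted chain, and the decay of correlations follows as in Section \ref{sec.mixing}.
\end{proof}

\begin{proof}[Proof of item 3 of Theorem \ref{thm.standard}]
The increment $\Delta=p_1-p_0$ is a $C^1$ function on $\T^2$. It is the sum of $k\sin(2\pi x)$ and of the displacements in $p$ produced by the maps $h_c$. Each $h_c$ preserves area and is supported in a small disc, so its displacement has zero average. Thus $\int\Delta\,dm=0$. By Theorem \ref{thm.mixing}, $(p_n-p_0)/\sqrt n$ converges in law to the centered Gaussian of variance $D(\Delta)$.

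Suppose that $D(\Delta)=0$. Since correlations decay faster than any power, the sums $p_n-p_0$ are then bounded in $L^2$. Hence $\Delta=w\circ g-w$ for some $w\in L^2(\T^2)$.

Consider the double covering $\{(x,p)\}=\R/\Z\times\R/2\Z$, to which $f_k$ lifts. The function $\exp(i\pi(p-w))$ is invariant by the lift of $g$. It changes sign under $p\mapsto p+1$, so it is not constant. By Proposition \ref{prop.cover}, this happens with probability zero.
\end{proof}

\end{document}
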